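\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=2.9cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Type II blow-up for every supercritical exponent]
{Single-point type II blow-up for the heat equation with every energy-supercritical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the equation
\[
u_t=\Delta u+u^p,\qquad n\geq 3,
\]
has positive solutions with type II blow-up at a single interior point for \emph{every} $p>\frac{n+2}{n-2}$. The domain is any smooth bounded domain. The boundary data depend on time and are $C^\infty$ up to and beyond the blow-up time. The solutions are radially decreasing and concentrate the regular steady state at the scale
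\[
\lambda(t)\sim e^{-\kappa/(T-t)}.
\]
Arbitrarily faster rates also occur, and every closed set is the set of singular times of a finite-energy solution.

Below the Joseph--Lundgren exponent, Matano and Merle ruled out radial type II blow-up for homogeneous boundary data. Our examples show that their theorem has no interior version, and we determine how it fails. In that range, every radially decreasing local solution with single-point type II blow-up ends exactly at the singular steady state, and its maximum grows at least like $e^{c/(T-t)}$. Thus the rate above is optimal up to the value of $\kappa$. Within this class, analytic boundary data force type I blow-up, while Gevrey data of any order greater than one do not.
\end{abstract}

\maketitle

\section{Introduction}

A solution of the Fujita equation
\begin{equation}\label{eq}
u_t=\Delta u+u^p,\qquad p>1,
\end{equation}
which becomes unbounded at a finite time $T$ is of type I if $(T-t)^{\frac1{p-1}}\|u(\cdot,t)\|_\infty$ stays bounded as $t\nearrow T$, and of type II otherwise. A basic problem of the theory, surveyed in \cite{QS}, is to decide for which exponents a type II singularity can form. Two thresholds are involved:
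\[
p_S=\frac{n+2}{n-2},\qquad
p_{JL}=\begin{cases}\infty&\text{if }3\le n\le 10,\\[2pt]
1+\frac{4}{n-4-2\sqrt{n-1}}&\text{if }n\ge 11.\end{cases}
\]

For $p<p_S$ the blow-up of positive solutions is of type I. This goes back to Giga and Kohn \cite{GK}. By \cite{PQS,Q} it is an \emph{interior} estimate, valid whatever the boundary values are. For $p=p_S$, Wang and Wei \cite{WW} proved the type I bound for positive solutions when $n\ge7$, while sign-changing type II solutions exist in low dimensions; see for instance \cite{Sch}. For $p\ge p_{JL}$, positive type II solutions were found by Herrero and Vel\'azquez \cite{HV} and by Seki \cite{Seki}, and nonradial ones in \cite{C,CMR}.

The range
\begin{equation}\label{MMrange}
p_S<p<p_{JL},
\end{equation}
which contains all supercritical exponents when $n\le10$, is the least understood. Matano and Merle \cite{MM04,MM09} and Mizoguchi \cite{Miz} excluded radial type II blow-up there, for the homogeneous Dirichlet problem in a ball and for large classes of solutions in $\R^n$. The published examples with a finite blow-up point use exponents that are critical in a lower dimension, so that an Aubin--Talenti bubble is available. Del Pino, Musso and Wei \cite{dPMW} treated $p=\frac{n+1}{n-3}$, $n\ge7$, with blow-up on a circle. Del Pino, Musso, Wei and Zhou \cite{dPMWZ} treated $p=3$, $n\ge5$, with a thin tube that collapses to a point, in $\R^n$ or in a symmetric domain with suitable boundary data. Very recently, Quittner and Souplet \cite{QS26} obtained type II growth of the $L^\infty(\R^n)$ norm for every $p>p_S$. Their solutions blow up at spatial infinity.

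In this paper we show that no relation between $p$ and an integer dimension is needed for a type II singularity at a point, and that no loss of radial symmetry is needed either. Such singularities exist for all $p>p_S$, including all $p>5$ in dimension three, once the boundary data are allowed to vary smoothly in time. Hence the threshold for the interior type I estimate is $p_S$ and not $p_{JL}$, even for radially decreasing solutions.

\subsection{Type II singularity for every supercritical exponent}

Let $n\ge3$, $p>p_S$ and $\alpha=\frac2{p-1}$. We denote by $U$ the radial solution of $\Delta U+U^p=0$ in $\R^n$ with $U(0)=1$, and put
\[
U_\la(x)=\la^{-\alpha}U\Big(\frac x\la\Big),\qquad
U_*(x)=L|x|^{-\alpha},\qquad L^{p-1}=\alpha(n-2-\alpha).
\]
Thus $U_*$ is the singular steady state. We consider the problem
\begin{equation}\label{ibvp}
\begin{cases}
u_t=\Delta u+u^p&\text{in }\Omega\times(0,T),\\
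u=g&\text{on }\partial\Omega\times(0,T),\\
u(\cdot,0)=u_0&\text{in }\Omega .
\end{cases}
\end{equation}

\begin{theorem}\label{thm1}
Let $n\ge3$ and $p>p_S$. There are positive constants $\kappa_*,\nu,C$, depending only on $n$ and $p$, with the following property. Let $\Omega$ be a smooth domain with $0\in\Omega$ and $\overline\Omega\subset B_R$. Let $0<T\le R^2$ and $\kappa\ge\kappa_*R^2$, and set
\[
\la(t)=R\exp\Big(-\frac{\kappa}{T-t}\Big).
\]
Then there are positive data $u_0\in C^\infty(\overline\Omega)$ and $g\in C^\infty(\partial\Omega\times[0,\infty))$ such that the solution of \eqref{ibvp} blows up at time $T$, and only at the origin. It is a positive decreasing function of $|x|$, and
\[
\|u(\cdot,t)\|_\infty=\la(t)^{-\alpha},\qquad
\Big|\frac{u(x,t)}{U_{\la(t)}(x)}-1\Big|\le C\Big(\frac{\la(t)}R\Big)^{\nu}
\quad\text{in }\Omega\times[0,T).
\]
As $t\nearrow T$, $u(\cdot,t)$ converges to $U_*$ smoothly on compact subsets of $\overline\Omega\setminus\{0\}$.
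\end{theorem}

The rates previously known at a finite blow-up point are at most polynomial; see the discussion in \cite{QS26}. In the range \eqref{MMrange}, both the exponential rate and the final profile in Theorem \ref{thm1} are forced. This is our second result. It assumes no boundary condition.

\begin{theorem}\label{thm2}
Let $n\ge 3$ and $p_S<p<p_{JL}$. There is $c_*=c_*(n,p)>0$ with the following property. Let $u$ be a positive, radially nonincreasing classical solution of \eqref{eq} in $B_R\times(0,T)$ such that $u(x,t)$ stays bounded as $t\nearrow T$ for each $x\ne0$. If $u$ has type II blow-up at time $T$, then
\[
u(x,T)=U_*(x)\quad\text{for }0<|x|<R,
\qquad\text{and}\qquad
\liminf_{t\nearrow T}\,(T-t)\log\|u(\cdot,t)\|_\infty\ge c_*R^2 .
\]
\end{theorem}

Together, the two theorems identify the slowest type II rate in this class:
\[
\log\|u(\cdot,t)\|_\infty\asymp\frac{R^2}{T-t}.
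\]
No rate between the type I rate and this exponential regime can occur.

\subsection{Main difficulties and novelties}

\noindent(1) \emph{Infinite Morse index.} In the range \eqref{MMrange}, the number of unstable directions of $U_\la$ in a fixed ball tends to infinity as $\la\to0$. This is an obstacle to gluing schemes based on finitely many orthogonality conditions. We avoid it by prescribing $u(0,t)$ and solving \eqref{eq} as an evolution in the \emph{radius}. In that direction $U_*$ is an attractor precisely when $p>p_S$.

The sideways Cauchy problem is classical. It produces Tychonoff's solutions \cite{T} and underlies the flatness method in control theory \cite{MRR}. It was used for semilinear equations by Guo and Littman \cite{GL} and by Laurent and Rosier \cite{LR}. Steering a solution slowly along a curve of steady states is an idea of Coron and Tr\'elat \cite{CT}. Those works concern bounded solutions. Here an unbounded curve of steady states has to be run through in finite time.

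\smallskip
\noindent(2) \emph{Complex time in the core.} The sideways problem is ill-posed. Data that are holomorphic in a time disc of radius $\varrho$ can be amplified by $e^{C/\varrho}$. The error of the ansatz $U_{\la(t)}$ is a positive power of $\la$, so we need $\varrho\gg1/|\log\la|$. On such a disc $\la(t)$ may wind many times around zero, and $U(r/\la(t))$ runs into the complex singularities of $U$. We overcome this by using the coordinate $\xi$ defined by $r=\la(t)^\xi$, which complexifies the radius together with the time.

\smallskip
\noindent(3) \emph{Unique continuation through the core.} The lower bound in Theorem \ref{thm2} is a unique continuation statement for $u-U_*$. This function solves a linear equation whose potential is of size $|x|^{-2}$, beyond the Hardy constant, and nothing is known about the dynamics near the origin. We use a Carleman estimate only in the region $|x|\gtrsim T-t$. In the remaining region we use the nonlinear energy and Pohozaev identities. They show that, in a time-averaged sense, the core is controlled by a surrounding annulus.

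\subsection{Further results and conjectures}

The construction allows much more general rates.

\begin{theorem}\label{thm3}
Let $n\ge3$ and $p>p_S$. Let $d:\R\to[0,1]$ be any $1$-Lipschitz function and let $\Sigma=\{d=0\}$. There is a positive, radially decreasing distributional solution
$u\in C\big(\R;H^1(B_1)\cap L^{p+1}(B_1)\big)$ of \eqref{eq}, smooth outside $\{0\}\times\Sigma$, such that $u(\cdot,t)=U_*$ for $t\in\Sigma$ and
\[
\frac{\alpha\kappa_*}{d(t)}\le\log\|u(\cdot,t)\|_\infty\le\frac{10\,\alpha\kappa_*}{d(t)}\qquad\text{for }t\notin\Sigma .
\]
\end{theorem}

Thus blow-up at a point can be faster than any prescribed rate, and it can be oscillatory. Moreover, every closed set, for instance a Cantor set, is the set of singular times of a solution. This contrasts with the immediate regularization proved for the homogeneous problem in \cite{FMP}.

Theorem \ref{thm2} and the construction also locate the regularity of the boundary data at which the type I estimate is lost.

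\begin{corollary}\label{cor1}
Let $p_S<p<p_{JL}$ and $\Omega=B_1$. Consider positive, radially nonincreasing solutions of \eqref{ibvp}, with $g=g(t)>0$, that blow up at time $T$ only at the origin.
\begin{itemize}
\item[(i)] If $g$ is real analytic in a neighborhood of $T$, the blow-up is of type I.
\item[(ii)] For every $\mathtt s>1$ there is such a solution with type II blow-up for which $g$ is of Gevrey order $\mathtt s$ on $[0,\infty)$.
\end{itemize}
\end{corollary}

In the whole space, an arbitrarily small force acting away from the singularity can replace the boundary data.

\begin{corollary}\label{cor2}
Let $p>p_S$, $k\in\mathbb N$ and $\ve>0$. There is a radial $f\in C^\infty(\R^n\times[0,1])$, supported in $\{\frac12\le|x|\le\frac34\}$ and with $\|f\|_{C^k}\le\ve$, for which the following holds. The equation $u_t=\Delta u+u^p+f$ in $\R^n$ has a positive radial solution, with smooth initial datum vanishing at infinity, that has type II blow-up at $t=1$, only at the origin.
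\end{corollary}

We do not obtain type II blow-up with zero boundary data and zero force. By \cite{MM04} this is impossible for radial solutions in a ball in the range \eqref{MMrange}, and we do not settle the nonradial question. Theorem \ref{thm1} does restrict how it can be settled: for $p>p_S$, no argument that is local near the singular point can prove the type I bound. We conjecture that the bound does hold for positive solutions of the Cauchy problem with compactly supported data when $n=3$ and $p>5$. It would also be interesting to find the best value of $c_*$.

\medskip
The paper is organized as follows. Section \ref{sec2} introduces the ansatz and estimates its error, and Section \ref{sec3} gives the choices of $\la$. The linear theory is in Section \ref{sec4}. In Section \ref{sec5} we solve the nonlinear problem and prove the existence results. Theorem \ref{thm2} and Corollary \ref{cor1}(i) are proved in Sections \ref{sec6} and \ref{sec7}. Two technical lemmas are proved in Appendix \ref{app}.

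\medskip
\noindent\textbf{Notation.} We write $r=|x|$. Unless stated otherwise, $C$ and $c$ are positive constants that depend only on $n$ and $p$.

\section{Approximate solution and error estimates}\label{sec2}

Put
\[
b=n-2-2\alpha,\qquad \beta=L^{p-1}=\alpha(n-2-\alpha).
\]
The condition $p>p_S$ is equivalent to $b>0$. For $u=r^{-\alpha}v(s,t)$ with $s=\log r$, equation \eqref{eq} becomes
\begin{equation}\label{EF}
v_{ss}+bv_s-\beta v+v^p=e^{2s}v_t .
\end{equation}

\subsection{The profile}

The steady state $U_\la$ corresponds to $v=q(s+\ell)$, where
\[
q(\rho)=e^{\alpha\rho}U(e^\rho),\qquad \ell=\log\frac1\la .
\]
We recall some classical facts; see \cite{JL} and \cite[Section 9]{QS}. One has $U>0$ and $U'<0$ on $(0,\infty)$, and $(q,q')\to(L,0)$ as $\rho\to+\infty$. The linearization of the stationary equation at $L$ has characteristic polynomial
\begin{equation}\label{char}
\mu^2+b\mu+(p-1)\beta ,
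\end{equation}
whose roots have negative real part. If $p<p_{JL}$, the roots are $-\frac b2\pm i\omega$ with $\omega>0$, and $U-U_*$ changes sign infinitely many times.

We work with the functions
\[
P=q^{p-1},\qquad Z=q'/q .
\]

\begin{lemma}\label{lem-profile}
There are $\eta\in(0,\frac14)$ and $\gamma\in(0,\frac12)$ such that $P$ and $Z$ extend holomorphically to a neighborhood of $\{\theta y:\ y\in\R,\ \theta\in\C,\ |\theta-1|\le\eta\}$. For $|\theta-1|\le\eta$ they satisfy
\begin{align*}
|P(\theta y)|+|Z(\theta y)-\alpha|&\le Ce^{y}&&\text{for }y\le0,\\
|P(\theta y)-\beta|+|Z(\theta y)|&\le Ce^{-\gamma y}&&\text{for }y\ge0 .
\end{align*}
Moreover, $\operatorname{Re}(\theta\mu)<0$ for both roots $\mu$ of \eqref{char}.
\end{lemma}

The proof is given in Appendix \ref{app}.

\subsection{The equation for the remainder}

Given $\la(t)=e^{-\ell(t)}$ with $\ell>0$, we look for a solution in the unit ball of the form
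\begin{equation}\label{ansatz}
u(x,t)=U_{\la(t)}(x)\big(1+\phi(\xi,t)\big),\qquad r=\la(t)^{\xi},\quad \xi\ge0 .
\end{equation}
The boundary is $\xi=0$, the core is at $\xi=1$, and the origin is $\xi=\infty$. We have $s=-\xi\ell$. From now on $P$ and $Z$ are evaluated at $s+\ell=(1-\xi)\ell(t)$. The $s$-derivative of $\phi$ is
\[
\phi':=-\ell(t)^{-1}\partial_\xi\phi ,
\]
and its time derivative at fixed $r$ is $\partial_t\phi+\xi\dot\ell\phi'$. We insert $v=q(1+\phi)$ in \eqref{EF} and divide by $q$. This shows that \eqref{ansatz} solves \eqref{eq} for $0<r<1$ if and only if
\begin{equation}\label{eq-phi}
\mathcal L\phi=\mathcal H[\phi],
\end{equation}
where
\begin{align*}
\mathcal L\phi&=\phi''+(b+2Z)\phi'+(p-1)P\phi,\\
\mathcal H[\phi]&=e^{-2\xi\ell}\Big(\partial_t\phi+\xi\dot\ell\,\phi'+\dot\ell Z(1+\phi)\Big)-P\Big((1+\phi)^p-1-p\phi\Big).
\end{align*}
We shall solve \eqref{eq-phi} for real $\xi$ and complex $t$.

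\subsection{Error estimates}

Let $K\ge1$ be a large constant. It will be fixed in Section \ref{sec5}, depending only on $n$ and $p$. Until then the constants $C$ do not depend on $K$.

\begin{definition}\label{def-adm}
Let $\mathcal I\subset\R$ be open. A function $\ell:\mathcal I\to[K,\infty)$ is \emph{admissible} if the following holds for every $t_0\in\mathcal I$, with $\ell_0=\ell(t_0)$. There is $\varrho\ge K/\ell_0$ such that the germ of $\ell$ at $t_0$ extends holomorphically to the disc $|t-t_0|<2\varrho$, and $|\ell(t)-\ell_0|\le\eta\ell_0$ in that disc.
\end{definition}

Fix such $t_0$, $\ell_0$ and $\varrho$, and put
\[
z=z(\xi)=e^{-\xi\ell_0/2}\in(0,1].
\]
At $t=t_0$ one has $z=\sqrt r$. The argument of $P$ and $Z$ is $\theta y$, with $\theta=\ell(t)/\ell_0$ and $y=(1-\xi)\ell_0$, so Lemma \ref{lem-profile} applies. For $|t-t_0|<\varrho$, Cauchy's inequality gives $|\dot\ell|\le\ell_0/\varrho\le\ell_0^2$. We also have $\operatorname{Re}\ell\ge\frac34\ell_0$, $\xi\ell_0z\le1$ and $|Z|\le Ce^{-\gamma y}=Ce^{-\gamma\ell_0}z^{-2\gamma}$. Hence, for $\xi\ge0$ and $|t-t_0|<\varrho$,
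\begin{equation}\label{coef}
|e^{-2\xi\ell}|\le z^3,\qquad |\xi\dot\ell|\le\frac1{\varrho z},\qquad
|\dot\ell Z|\le \frac{C\ell_0^2e^{-\gamma\ell_0}}{z},\qquad |P|\le C .
\end{equation}
In particular, the error of the approximate solution $U_{\la(t)}$ satisfies
\begin{equation}\label{error}
|\mathcal H[0]|\le C\ell_0^2e^{-\gamma\ell_0}z^2 .
\end{equation}

\section{The choices of \texorpdfstring{$\la$}{lambda}}\label{sec3}

Set $\kappa_*=24K/\eta$.

\begin{lemma}\label{lem-adm}
\begin{itemize}
\item[(i)] If $\kappa\ge\kappa_*$, then $\ell(t)=\kappa/(T-t)$ is admissible on $(T-2,T)$.
\item[(ii)] For each $\sigma\ge1$ there are $c_\sigma,\kappa_\sigma>0$ such that $\ell(t)=\kappa_\sigma(T-t)^{-\sigma}$ is admissible on $(T-2,T)$, with $\varrho=c_\sigma(T-t_0)$.
\item[(iii)] If $d:\R\to[0,1]$ is $1$-Lipschitz, then
\[
\ell(t)=\kappa_*\int_\R\frac{dt'}{(t-t')^2+d(t')^2}
\]
is admissible on $\{d>0\}$, and $\kappa_*/d\le\ell\le10\kappa_*/d$ there.
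\end{itemize}
\end{lemma}

\begin{proof}
For (i) take $\varrho=\eta(T-t_0)/4$. In the disc of radius $2\varrho$ we have $|\ell(t)/\ell_0-1|=|t-t_0|/|T-t|\le\eta$. Moreover $\varrho\ell_0=\eta\kappa/4\ge K$ and $\ell_0\ge\kappa/2\ge K$. For (ii), first choose $c_\sigma$ so small that $|\ell(t)/\ell_0-1|\le\eta$ in the disc, and then choose $\kappa_\sigma$ large.

For (iii) let $d_0=d(t_0)>0$ and $h=t_0-t'$. The Lipschitz bound gives
\[
\tfrac13(h^2+d_0^2)\le h^2+d(t')^2\le3(h^2+d_0^2).
\]
Hence $\frac\pi3\kappa_*/d_0\le\ell_0\le3\pi\kappa_*/d_0$. Take $\varrho=\eta d_0/24$, so that $\varrho\ell_0\ge K$. For complex $t$ with $|t-t_0|<2\varrho$,
\[
|(t-t')^2-h^2|\le4\varrho|h|+4\varrho^2\le\frac\eta6(h^2+d_0^2)\le\frac\eta2\big(h^2+d(t')^2\big).
\]
So the integrand is holomorphic in this disc, and it differs from its value at $t_0$ by at most $\eta$ times that value.
\end{proof}

\section{Linear theory}\label{sec4}

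We invert $\mathcal L$ by integrating outward from the origin. Let
\[
A=\begin{pmatrix}0&1\\-(p-1)P&-b-2Z\end{pmatrix},
\]
and let $\mathcal M(\xi,\tilde\xi;t)$ solve $\partial_\xi\mathcal M=-\ell(t)A\mathcal M$ with $\mathcal M(\tilde\xi,\tilde\xi;t)=\mathrm{Id}$. We define $\phi=\mathcal Tf$ by
\begin{equation}\label{def-T}
\begin{pmatrix}\phi\\ \phi'\end{pmatrix}(\xi,t)
=\ell(t)\int_\xi^\infty\mathcal M(\xi,\tilde\xi;t)\begin{pmatrix}0\\ f(\tilde\xi,t)\end{pmatrix}d\tilde\xi .
\end{equation}
Then $\mathcal L\mathcal Tf=f$.

As in the abstract Cauchy--Kovalevskaya theorem \cite{N}, we let the time disc shrink along the evolution. Set
\[
\mathcal D=\Big\{(\xi,t)\in[0,\infty)\times\C:\ |t-t_0|<\varrho\Big(1-\frac z2\Big)\Big\},\qquad
\Lambda=\frac{\gamma\ell_0}4 .
\]
Let $\mathcal X$ be the Banach space of continuous functions on $\mathcal D$, holomorphic in $t$, with finite norm
\[
\|f\|=\sup_{\mathcal D}\frac{|f(\xi,t)|}{z\,e^{\Lambda z}} .
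\]

\begin{prop}\label{prop-lin}
Let $f\in\mathcal X$ and $\phi=\mathcal Tf$. Then $\phi$, $\phi'$ and $\partial_t\phi$ are continuous on $\mathcal D$ and holomorphic in $t$, and
\[
|\phi|+|\phi'|+\varrho z\,|\partial_t\phi|\le C\|f\|\,e^{\Lambda z}\min\{z,\Lambda^{-1}\}\quad\text{in }\mathcal D .
\]
\end{prop}

\begin{proof}
The matrix $\mathcal M$ is holomorphic in $t$. In the variable $y=(1-\xi)\ell_0$ it solves $\partial_y\mathcal M=\theta A(\theta y)\mathcal M$. By Lemma \ref{lem-profile}, $A(\theta y)$ converges exponentially as $y\to\pm\infty$ to
\[
A_+=\begin{pmatrix}0&1\\-(p-1)\beta&-b\end{pmatrix},\qquad
A_-=\begin{pmatrix}0&1\\0&2-n\end{pmatrix}.
\]
The eigenvalues of $A_-$ are $0$ and $2-n$, and those of $A_+$ are the roots of \eqref{char}. Thus $e^{y\theta A_\pm}$ is bounded for $y\ge0$, uniformly in $|\theta-1|\le\eta$. Gronwall's inequality on each half-line gives $|\mathcal M(\xi,\tilde\xi;t)|\le C$ for $\xi\le\tilde\xi$.

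The entry $\mathcal M_{12}$ vanishes at $\xi=\tilde\xi$ and has bounded $y$-derivative. With $\tilde z=z(\tilde\xi)\le z$, it follows that
\begin{equation}\label{M12}
|\mathcal M_{12}(\xi,\tilde\xi;t)|\le C\min\Big\{1,\,2\log\frac z{\tilde z}\Big\}\le C\,\frac{z-\tilde z}{z}.
\end{equation}

Since $\ell_0\,d\tilde\xi=-2\,d\tilde z/\tilde z$, formula \eqref{def-T} yields
\[
|\phi|+|\phi'|\le C\|f\|\int_0^ze^{\Lambda\tilde z}\,d\tilde z\le C\|f\|e^{\Lambda z}\min\{z,\Lambda^{-1}\}.
\]
It also shows that $\phi$ and $\phi'$ are continuous on $\mathcal D$ and holomorphic in $t$. By Cauchy's formula the same is true of $\partial_t\phi$.

Now let $(\xi,t)\in\mathcal D$ and $\tilde\xi>\xi$. The function $\ell(\cdot)\mathcal M_{12}(\xi,\tilde\xi;\cdot)f(\tilde\xi,\cdot)$ is holomorphic in the disc of radius $\varrho(z-\tilde z)/2$ about $t$. In Cauchy's inequality, the factor $z-\tilde z$ from this radius cancels against the one in \eqref{M12}. We obtain
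\[
\big|\partial_t\big(\ell\mathcal M_{12}f\big)\big|\le\frac{C\ell_0}{\varrho z}\,\|f\|\,\tilde z\,e^{\Lambda\tilde z}.
\]
Integration in $\tilde\xi$ gives the bound for $\partial_t\phi$.
\end{proof}

\section{Solving the nonlinear problem}\label{sec5}

\subsection{The fixed point formulation}

\begin{prop}\label{prop-main}
If $K=K(n,p)$ is large enough, the following holds. Let $\ell$ be admissible on $\mathcal I$ and let $\la=e^{-\ell}$. Then \eqref{eq} has a smooth positive radial solution in $B_1\times\mathcal I$ such that $u(0,t)=\la(t)^{-\alpha}$, $-Cu\le ru_r<0$ for $r>0$, and
\begin{equation}\label{est-u}
\Big|\frac u{U_{\la}}-1\Big|\le C\la^{\gamma/2},\qquad
\frac{|u_t|}u\le C\ell^2\Big(\min\Big\{1,\frac{\la^\gamma}{r^\gamma}\Big\}+\la^{\gamma/2}\Big).
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: contraction.} Fix $t_0\in\mathcal I$. We solve $f=\mathcal F(f):=\mathcal H[\mathcal Tf]$ in the ball
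\[
\mathcal B=\{f\in\mathcal X:\ \|f\|\le e^{-3\gamma\ell_0/4}\}.
\]
For $f\in\mathcal B$ and $\phi=\mathcal Tf$, Proposition \ref{prop-lin} gives
\begin{equation}\label{est-phi}
|\phi|+|\phi'|+\varrho z|\partial_t\phi|\le Ce^{-\gamma\ell_0/2}z\quad\text{in }\mathcal D .
\end{equation}
Since $\ell_0\ge K$, we have $|\phi|\le\frac12$ for large $K$. Hence $(1+\phi)^p$ is holomorphic in $t$.

Let $f_1,f_2\in\mathcal B$ and $\hat\phi=\mathcal T(f_1-f_2)$. By \eqref{coef} and \eqref{est-phi},
\[
|\mathcal F(f_1)-\mathcal F(f_2)|\le\frac{z^2}{\varrho}\Big(\varrho z|\partial_t\hat\phi|+|\hat\phi'|\Big)
+C\Big(\ell_0^2e^{-\gamma\ell_0}+e^{-\gamma\ell_0/2}\Big)|\hat\phi| .
\]
We apply Proposition \ref{prop-lin}, with the bound $\Lambda^{-1}$ in the first term and the bound $z$ in the second. This gives
\[
\|\mathcal F(f_1)-\mathcal F(f_2)\|\le C\Big(\frac1{\varrho\Lambda}+e^{-\gamma\ell_0/2}\Big)\|f_1-f_2\| .
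\]
Since $\varrho\Lambda\ge\gamma K/4$, the Lipschitz constant is at most $\frac12$ for large $K$. By \eqref{error}, we also have $\|\mathcal F(0)\|\le\frac12e^{-3\gamma\ell_0/4}$ for large $K$. So $\mathcal F$ is a contraction of $\mathcal B$. Its fixed point gives a solution $\phi$ of \eqref{eq-phi} in $\mathcal D$ that satisfies \eqref{est-phi}.

\smallskip
\emph{Step 2: the solution $u$.} The fixed point is the limit of the iterates $\mathcal F^j(0)$. The formulas for $\mathcal H$ and $\mathcal T$ involve neither $t_0$ nor $\varrho$. By induction, for real $t$ near $t_0$ each iterate is real and is determined by the germ of $\ell$ at $t$. So the local solutions fit together into one real function $\phi$ on $[0,\infty)\times\mathcal I$.

Then \eqref{ansatz} defines a positive classical solution for $0<r<1$. By \eqref{est-phi} it extends continuously to $r=0$, with $u(0,t)=\la(t)^{-\alpha}$. It is locally bounded and $n\ge3$, so a cut-off argument shows that it is a distributional solution across $r=0$. Hence it is smooth.

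Next,
\[
\frac{u_t}u=\dot\ell Z+\frac{\partial_t\phi+\xi\dot\ell\phi'}{1+\phi},\qquad
\frac{ru_r}u=Z-\alpha+\frac{\phi'}{1+\phi}.
\]
We evaluate \eqref{coef} and \eqref{est-phi} at $t=t_0$ and use $1/\varrho\le\ell_0$ and Lemma \ref{lem-profile}. This gives \eqref{est-u} and $r|u_r|\le Cu$.

\smallskip
\emph{Step 3: monotonicity.} The function $Z(\rho)-\alpha=e^\rho U'(e^\rho)/U(e^\rho)$ is negative and tends to $-\alpha$ as $\rho\to\infty$. So it is at most $-c$ for $\rho\ge0$, and $u_r<0$ for $r\ge\la$ if $K$ is large. For $r\le\la$ we have $u^{p-1}\ge ce^{2\ell}$ and $|u_t|\le C\ell^2u$. Hence $\Delta u=u_t-u^p<0$ in $B_\la$ for large $K$, and $u_r<0$ for $0<r\le\la$ as well.
\end{proof}

\subsection{Continuation through the singular times}

\begin{lemma}\label{lem-cont}
Let $\mathcal J$ be an open interval and let $\Sigma\subset\mathcal J$ be relatively closed. Let $\ell$ be admissible on $\mathcal J\setminus\Sigma$, with $\ell(t)\to\infty$ as $t$ tends to any point of $\Sigma$. Extend the solution of Proposition \ref{prop-main} by $u(\cdot,t)=U_*$ for $t\in\Sigma$. Then $u$ is a smooth solution of \eqref{eq} in $(B_1\setminus\{0\})\times\mathcal J$. It is a distributional solution in $B_1\times\mathcal J$ and belongs to $C(\mathcal J;H^1(B_1)\cap L^{p+1}(B_1))$.
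\end{lemma}

\begin{proof}
By \eqref{est-u}, both $u-U_*$ and $u_t$ tend to zero as $t$ approaches a point of $\Sigma$, locally uniformly in $r>0$. By the mean value theorem on the components of $\mathcal J\setminus\Sigma$, the extension is $C^1$ in $t$ for $r>0$, with $u_t=0$ on $\Sigma$. Since $U_*$ is a steady state, the identity $\Delta u=u_t-u^p$ holds in $B_1\setminus\{0\}$ at every time. So $u$ is a continuous positive distributional solution for $r>0$, and it is smooth there by parabolic regularity.

We have $u\le Cr^{-\alpha}$ and $|u_r|\le Cr^{-\alpha-1}$, and $2\alpha+2=\alpha(p+1)<n$. The remaining assertions follow by cutting off near $r=0$ and by dominated convergence.
\end{proof}

\subsection{Proofs of the existence results}

\begin{proof}[Proof of Theorem \ref{thm1}]
By scaling we may take $R=1$. Apply Lemma \ref{lem-cont} with $\mathcal J=(T-2,\infty)$, $\Sigma=[T,\infty)$ and $\ell=\kappa/(T-t)$, which is admissible by Lemma \ref{lem-adm}(i). Let $u_0$ and $g$ be the restrictions of $u$ to $\overline\Omega\times\{0\}$ and $\partial\Omega\times[0,\infty)$. They are smooth and positive. The other assertions follow from Proposition \ref{prop-main}, with $\nu=\gamma/2$.
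\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Apply Lemma \ref{lem-cont} with $\mathcal J=\R$ and the function $\ell$ of Lemma \ref{lem-adm}(iii). For $t\notin\Sigma$ we have $\log\|u(\cdot,t)\|_\infty=\alpha\ell(t)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}(ii)]
Choose $\sigma\ge1$ with $1+1/\sigma\le\mathtt s$. Take $T=1$ and $\ell$ as in Lemma \ref{lem-adm}(ii). The solution is continuous up to $r=1$, with boundary value
\[
g(t)=P(\ell(t))^{\frac1{p-1}}\big(1+\phi(0,t)\big).
\]
By Lemma \ref{lem-profile} and \eqref{est-phi}, $g-L$ is holomorphic and bounded by $Ce^{-\gamma\ell(t_0)/2}$ in the disc $|t-t_0|<c_\sigma(T-t_0)/2$. Cauchy's inequalities give
\[
|\partial_t^j(g-L)(t_0)|\le C\,j!\,\Big(\frac{2}{c_\sigma(T-t_0)}\Big)^j\exp\Big(-\frac{\gamma\kappa_\sigma}{2(T-t_0)^\sigma}\Big)\le C_\sigma^{j+1}(j!)^{1+1/\sigma}.
\]
The middle expression tends to zero as $t_0\nearrow T$. So $g$, extended by $L$ for $t\ge T$, is of Gevrey order $1+1/\sigma$.
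\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Let $u$ be the solution in $B_1\times(-1,\infty)$ from the proof of Theorem \ref{thm1}, with $T=1$. Let $\chi$ be a radial cut-off function, equal to $1$ in $B_{1/2}$ and supported in $B_{3/4}$. Put
\[
\tilde u=\chi u+(1-\chi)U_*,\qquad f=\tilde u_t-\Delta\tilde u-\tilde u^p .
\]
Then $f$ is smooth and supported in $\{\frac12\le r\le\frac34\}$. As $\kappa\to\infty$, $u\to U_*$ uniformly in $\{\frac14<r<1\}\times(-1,\infty)$. By interior estimates, $f\to0$ in $C^k(\R^n\times[0,1])$. So $\tilde u$ is the required solution when $\kappa$ is large.
\end{proof}

\section{The final profile}\label{sec6}

In this section and the next, $p_S<p<p_{JL}$, and $u$ is a type II solution as in Theorem \ref{thm2}. By comparison with the heat equation, $u$ is bounded below by a positive constant on compact subsets of $B_R\times(0,T]$. By monotonicity in $r$ and parabolic estimates, it extends smoothly to $(B_R\setminus\{0\})\times(0,T]$.

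This section localizes the intersection argument of Matano and Merle \cite{MM04}; see also \cite{MM09,Miz}. We use the Sturm theorem in the following form \cite{A,CP}.

\begin{lemma}\label{lem-sturm}
Let $0\le r_1<r_2$. Let $w\not\equiv0$ be a radial classical solution of $w_t=\Delta w+V(r,t)w$ in $\{r_1\le|x|\le r_2\}\times[t_1,t_2]$, with $V$ bounded. Suppose that on each boundary sphere (only the outer one if $r_1=0$) the function $w$ either never vanishes or vanishes identically. Then the number of sign changes of $w(\cdot,t)$ is finite for $t>t_1$ and is nonincreasing. If $r_1=0$, it drops strictly across each $t\in(t_1,t_2)$ at which $w(0,t)=0$.
\end{lemma}

\begin{lemma}\label{lem-zeros}
Suppose that $u(0,t)$ is increasing for $t$ near $T$. Then, for every $r_0\in(0,R]$, the number of sign changes of $u(\cdot,t)-U_*$ in $(0,r_0)$ is unbounded as $t\nearrow T$.
\end{lemma}

\begin{proof}
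The function $h(t)=u(0,t)^{1-p}$ decreases to $0$. We claim that there are $t_j\to T$ such that, with $h_j=h(t_j)$,
\[
t_j+h_j<T,\qquad h(t_j+h_j)/h_j\to1 .
\]
Otherwise there is $\ve\in(0,1)$ such that, for all $t$ near $T$, either $t+h(t)\ge T$ or $h(t+h(t))\le(1-\ve)h(t)$. Iterating the map $t\mapsto t+h(t)$ then gives $T-t\le h(t)/\ve$. This is the type I bound, a contradiction.

Put $u_j(x,t)=h_j^{\alpha/2}u(h_j^{1/2}x,t_j+h_jt)$ for $0\le t\le1$. Then $0<u_j\le u_j(0,t)$, and $u_j(0,t)\to1$ uniformly. A subsequence converges locally uniformly in $\R^n\times(0,1)$ to a bounded radial classical solution $\bar u$ with $\bar u(0,t)\equiv1$. If $\bar u\ne U$ at some point, we apply Lemma \ref{lem-sturm} to $\bar u-U$ on a short time interval. A finite zero number would then drop infinitely many times, which is impossible. Hence $\bar u\equiv U$. The conclusion follows, because $U_*$ is scale invariant and $U-U_*$ changes sign infinitely many times.
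\end{proof}

\begin{prop}\label{prop-final}
We have $u(\cdot,T)=U_*$ in $B_R\setminus\{0\}$.
\end{prop}

\begin{proof}
Suppose that $u(r_0,T)\ne U_*(r_0)$ for some $r_0\in(0,R)$. The function $u-U_*$ is negative near $r=0$, locally uniformly in $t<T$. By Lemma \ref{lem-sturm}, its number of sign changes in $(0,r_0)$ stays bounded as $t\nearrow T$. This contradicts Lemma \ref{lem-zeros} once we show that $u(0,t)$ is eventually increasing.

Both $u_t$ and $w=\alpha u+ru_r-2(T-t)u_t$ solve the linearized equation. They cannot both vanish identically at $t=T$. Indeed, $u(\cdot,T)$ would then be a positive steady state, homogeneous of degree $-\alpha$, and so it would equal $U_*$. Thus one of the two functions does not vanish on some sphere for $t$ near $T$. By Lemma \ref{lem-sturm}, its value at the origin has a fixed sign for $t$ near $T$. Now
\[
w(0,t)=-2(T-t)^{1-\frac\alpha2}\frac{d}{dt}\Big((T-t)^{\frac\alpha2}u(0,t)\Big).
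\]
So either $u(0,t)$ or $(T-t)^{\alpha/2}u(0,t)$ is eventually monotone. Both are positive and unbounded. In either case $u(0,t)$ is eventually increasing.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}(i)]
Suppose that the blow-up is of type II. Then $u(\cdot,T)=U_*$ by Proposition \ref{prop-final}. By the equation, all time derivatives of $u-U_*$ vanish at $t=T$. Since $u$ is smooth up to $r=1$, the same holds for $g-L$, and analyticity gives $g\equiv L$ near $T$. Thus $u_t$ and $u-U_*$ vanish on $\partial B_1$ for $t$ near $T$. By Lemma \ref{lem-sturm}, $u(0,t)$ is eventually increasing, and the number of sign changes of $u-U_*$ stays bounded. This contradicts Lemma \ref{lem-zeros}.
\end{proof}

The final profile also gives a bound with a universal constant.

\begin{lemma}\label{lem-bound}
We have $u\le Cr^{-\alpha}$ in $B_R\times(0,T)$. Moreover, $|u_r|\le Cr^{-\alpha-1}$ for $t\ge T/2$ and $r\le r_*:=\min\{R/3,\sqrt T/2\}$.
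\end{lemma}

\begin{proof}
Let $\varphi_1$ be the first Dirichlet eigenfunction of $B_1$, with $\varphi_1(0)=1$ and eigenvalue $\mu_1$. Fix $r<R$ and $t<T$. Note that $u(\cdot,t)\ge u(r,t)$ in $B_r$.

Suppose that $T-t\le r^2$. By comparison, $u(x,t')\ge u(r,t)e^{-\mu_1}\varphi_1(x/r)$ in $B_r\times[t,T)$. Taking $|x|=r/2$ and $t'\to T$ gives $u(r,t)\le CU_*(r/2)$.

Suppose that $T-t>r^2$. We use Kaplan's eigenfunction argument. The mean $Y$ of $u$ over $B_r$ with weight $\varphi_1(x/r)$ satisfies $\dot Y\ge Y^p-\mu_1r^{-2}Y$, and it is finite on $[t,t+r^2]$. Hence $u(r,t)\le Y(t)\le Cr^{-\alpha}$.

The gradient bound follows from rescaled interior estimates.
\end{proof}

\section{The minimal rate}\label{sec7}

By scaling we take $R=3$. We write
\[
w=r^\alpha(u-U_*),\qquad X=(w,w_s),\qquad s=\log r .
\]
By Lemma \ref{lem-bound}, $|X|\le C$ for $r\le r_*$ and $t\ge T/2$. By \eqref{EF},
\begin{equation}\label{eq-w}
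w_{ss}+bw_s+G'(w)=r^2w_t,\qquad G'(w)=(L+w)^p-\beta(L+w),\quad G(0)=0 .
\end{equation}
On the range of $w$ we have $|G(w)|\le Cw^2$.

We use a large number $m\ge 1$, a small number $a\in(0,\frac1{32}]$ with $m^2a\le1$, and a time $t_1\in(T/2,T)$ such that
\[
2(T-t_1)\le a,\qquad 10\,m\,(T-t_1)\le r_* .
\]
For $0<\ve\le T-t_1$ and $t_1\le t\le T$ we set
\[
\tau=T-t+\ve,\qquad \delta=m\tau,\qquad y=\frac r\delta,\qquad \Theta=\delta^{b-4}e^{2a/\tau}.
\]
Thus $\tau\le a$, $m^2\tau\le1$ and $5\delta\le r_*$. In this section the constants $C$ and $c$ do not depend on $m$, $a$, $t_1$ or $\ve$. We write $C'$ for constants that may depend on $u$, $m$, $a$ and $t_1$, but not on $\ve$.

\subsection{The inner estimate}

Let $\chi=\chi(y)$ be a smooth cut-off function, equal to $1$ for $y\le4$ and to $0$ for $y\ge5$. Define
\begin{align*}
E(t)&=\int\chi^2\Big(\frac12w_s^2-G(w)\Big)y^b\,ds,&
D(t)&=\delta^4\int\chi^2w_t^2\,y^{b+2}\,ds,\\
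I(t)&=\int_{y\le5}|X|^2y^{b+2}\,ds,&
J(t)&=\int_{3\le y\le5}|X|^2\,ds .
\end{align*}
The first three quantities measure the energy, the dissipation and the size of the core. The last one involves only an annulus.

\begin{prop}\label{prop-inner}
There is $c_0=c_0(n,p)\in(0,1)$ such that, if $m^2a\le c_0$, then
\[
\int_{t_1}^T\Theta\,(D+I)\,dt\le C\int_{t_1}^T\Theta J\,dt+C' .
\]
\end{prop}

\begin{proof}
\emph{Step 1: $I\le C(D+J)$.} Fix $t<T$. For small $|X|$, equation \eqref{eq-w} reads
\[
X_s=A_+X+O(|X|^2)+(0,\delta^2y^2w_t).
\]
Since $p<p_{JL}$, the eigenvalues of $A_+$ are $-\frac b2\pm i\omega$ with $\omega\neq0$. So there is a scalar product on $\R^2$ with $\langle A_+X,X\rangle_*=-\frac b2|X|_*^2$. Put $Y=\min\{|X|_*,\ve_0\}$, where $\ve_0=\ve_0(n,p)$ is small. Then $Y$ is locally Lipschitz in $s$, and
\[
-Y_s\le\frac{b+1}2\,Y+C\delta^2y^2|w_t|\quad\text{a.e.}
\]
Since $X$ is bounded, we also have $|X|\le CY$. This is why no smallness is needed in the core.

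Choose a point with $3\le y\le4$ at which $|X|^2\le CJ$, and integrate inward from it. For $y\le3$, the Cauchy--Schwarz inequality gives
\[
y^{\frac{b+1}2}|X|\le C\sqrt J+C\delta^2\int_{y\le4}y^{\frac{b+5}2}|w_t|\,ds\le C\big(\sqrt J+\sqrt D\big).
\]
We square this bound and integrate it against $y\,ds$. This proves the claim.

\smallskip
\emph{Step 2: $|E|\le C(D+J)$.} Let $H=\frac12w_s^2+G(w)$. From \eqref{eq-w} we get the Pohozaev identity
\[
(y^bH)_s=-b\Big(\frac12w_s^2-G(w)\Big)y^b+\delta^2y^{b+2}w_tw_s .
\]
We multiply by $\chi^2$ and integrate. There is no contribution from $s=-\infty$, because $H$ is bounded and $b>0$. Hence $b|E|\le CJ+\sqrt{DI}$, and Step 1 applies.

\smallskip
\emph{Step 3: the energy identity.} We differentiate $E$, integrate by parts and use \eqref{eq-w}:
\[
\delta^2\dot E=-D-2\delta^2\int\chi\chi_sw_sw_t\,y^b\,ds
+\delta^2\int\partial_t(\chi^2)\Big(\frac12w_s^2-G(w)\Big)y^b\,ds-b\,\delta\dot\delta\,E .
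\]
The second term on the right is at most $C\sqrt{DJ}$. Since $|\delta\dot\delta|=m^2\tau\le m^2a\le1$, the third is at most $CJ$, and the fourth is at most $Cm^2a|E|$. Moreover,
\[
\Big|\frac d{dt}(\delta^2\Theta)\Big|\le m^2\big(2a+|b-2|\tau\big)\Theta\le Cm^2a\,\Theta .
\]
By Step 2, if $c_0$ is small,
\[
\frac d{dt}\big(\delta^2\Theta E\big)\le\Theta\Big(-\frac12D+CJ+Cm^2a|E|\Big)\le\Theta\Big(-\frac14D+CJ\Big).
\]
At $t=t_1$ the quantity $\delta^2\Theta E$ is bounded by $C'$. As $t\nearrow T$ it tends to zero. Indeed, $\delta$ and $\Theta$ have finite positive limits because $\ve>0$, and $E\to0$ by Proposition \ref{prop-final} and dominated convergence. Integration over $(t_1,T)$ gives the bound for $D$. Step 1 then gives the bound for $I$.
\end{proof}

\subsection{The outer estimate}

We need a Carleman inequality for the one-dimensional heat operator. It is proved in Appendix \ref{app} by the usual commutator method; compare \cite{ESS}. Put
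\[
\varphi(r)=a+\frac{r(2-r)}{16},\qquad \Phi(r,\tau)=\frac{\varphi(r)}\tau-\log r .
\]

\begin{lemma}\label{lem-carleman}
There are absolute constants $m_0$ and $C$ such that the following holds for $m\ge m_0$. Let $\psi$ be smooth on $(0,\infty)\times[t_1,T]$, supported in $\{m\tau\le r\le\frac52\}$, and zero at $t=t_1$ and at $t=T$. Then
\[
\iint e^{2\Phi}\Big(\frac{\psi^2}{\tau^2r^2}+\frac{\psi_r^2}{r^2}\Big)\,dr\,dt\le C\iint e^{2\Phi}(\psi_t-\psi_{rr})^2\,dr\,dt .
\]
\end{lemma}

\begin{prop}\label{prop-outer}
If $m\ge m_1(n,p)$, then
\[
\int_{t_1}^T\Theta J\,dt\le Ce^{-m/4}\int_{t_1}^T\Theta I\,dt+C' .
\]
\end{prop}

\begin{proof}
The function $\Psi=r^{\frac{n-1}2}(u-U_*)=r^{\frac{b+1}2}w$ vanishes at $t=T$. By Lemma \ref{lem-bound}, it satisfies $\Psi_t-\Psi_{rr}=V\Psi$ with $|V|\le Cr^{-2}$. We apply Lemma \ref{lem-carleman} to
\[
\psi=\zeta_1(y)\,\zeta_2(r)\,\zeta_3(t)\,\Psi .
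\]
Here $\zeta_1$ increases from $0$ to $1$ on $[1,2]$, $\zeta_2$ decreases from $1$ to $0$ on $[\frac94,\frac52]$, and $\zeta_3$ increases from $0$ to $1$ on $[t_1,t_2]$, where $t_2=(t_1+T)/2$. The expression $\psi_t-\psi_{rr}$ contains three kinds of terms.

The term $V\psi$ satisfies $|V\psi|^2\le Cm^{-2}\psi^2/(\tau r)^2$, because $r\ge m\tau$. It is absorbed by the left-hand side if $m$ is large.

The terms with derivatives of $\zeta_2$ or $\zeta_3$ contribute at most $C'$. Indeed, $\varphi\le0$ for $r\ge\frac94$, and $\tau\ge T-t_2$ for $t\le t_2$.

The terms with derivatives of $\zeta_1$ are supported in $1\le y\le2$. Since $1/\tau\le\delta^{-2}$, they are bounded by $C(\delta^{-2}|\Psi|+\delta^{-1}|\Psi_r|)$.

For $1\le y\le5$ we have $2\varphi/\tau=2a/\tau+my/4+O(1)$, because $m^2\tau\le1$. So in this region, up to factors between $c$ and $C$,
\[
e^{2\Phi}\big(\delta^{-4}\Psi^2+\delta^{-2}\Psi_r^2\big)\,dr\ \asymp\ \Theta\,e^{my/4}\,|X|^2\,ds .
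\]
On the left-hand side of the Carleman inequality we keep only the region $3\le y\le5$, $t\ge t_2$, where $\psi=\Psi$. We obtain
\[
e^{3m/4}\int_{t_2}^T\Theta J\,dt\le Ce^{m/2}\int_{t_1}^T\Theta I\,dt+C' .
\]
The integral of $\Theta J$ over $(t_1,t_2)$ is at most $C'$, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

The first assertion is Proposition \ref{prop-final}. For the second, we choose the constants in the following order. First we fix $m=m(n,p)\ge m_1$ so large that $e^{-m/4}$ times the product of the constants $C$ in Propositions \ref{prop-inner} and \ref{prop-outer} is at most $\frac12$. Then we put $a=\min\{\frac1{32},c_0m^{-2}\}$, and finally we choose $t_1$.

Since $\ve>0$, the integral of $\Theta I$ is finite and can be absorbed. The two propositions therefore give
\begin{equation}\label{closed}
\int_{t_1}^T\Theta D\,dt\le C'\qquad\text{for all }0<\ve\le T-t_1 .
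\end{equation}

Let $t\in(t_1,T)$ and take $\ve=T-t$. On the time interval $[t,T]$ we have $\tau\le2\ve$ and $\ve\le\delta\le1$. Hence, on this interval,
\[
\|u_t\|_{L^2(B_\ve)}^2\le C\delta^{b-2}D\le Ce^{-a/\ve}\,\Theta D .
\]
Since $u(\cdot,T)=U_*$, it follows from \eqref{closed} that
\begin{equation}\label{L2}
\|u(\cdot,t)-U_*\|_{L^2(B_\ve)}^2\le\ve\int_t^T\|u_t\|^2_{L^2(B_\ve)}\,dt'\le C'e^{-a/\ve}.
\end{equation}

Write $u(0,t)=\la^{-\alpha}$. Then $u(\cdot,t)\le\frac12U_*$ in $B_{c\la}$. So the left-hand side of \eqref{L2} is at least $c\min\{\la,\ve\}^{b+2}$. For small $\ve$ this forces $\la^{b+2}\le C'e^{-a/\ve}$. Therefore
\[
\liminf_{t\nearrow T}\,(T-t)\log u(0,t)\ge\frac{\alpha a}{b+2}.
\]
This is the assertion for $R=3$, with $c_*=\frac{\alpha a}{9(b+2)}$. The general case follows by scaling.\qed

\appendix

\section{Proofs of technical lemmas}\label{app}

\begin{proof}[Proof of Lemma \ref{lem-profile}]
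We extend $P$ and $Z$ to three regions.

Near $r=0$ the function $U$ is even and real analytic. Hence
\[
P=e^{2\rho}U(e^\rho)^{p-1},\qquad Z-\alpha=\frac{e^\rho U'(e^\rho)}{U(e^\rho)}
\]
are convergent power series in $e^{2\rho}$ without constant term. They are holomorphic and $O(e^{2\operatorname{Re}\rho})$ in a half-plane $\operatorname{Re}\rho<-y_0$, with $y_0>0$.

On the real line the pair $(P,Z)$ solves the polynomial system
\[
P'=(p-1)PZ,\qquad Z'=\beta-P-bZ-Z^2 .
\]
Write it as $W'=F(W)$ for $W=(P-\beta,Z)$. Then $W(\rho)\to0$ as $\rho\to+\infty$, and the eigenvalues of $DF(0)$ are the roots of \eqref{char}. So there are a Hermitian product on $\C^2$ and numbers $\gamma\in(0,\frac12)$ and $\eta_0,\ve_1>0$ such that
\[
\operatorname{Re}\langle\theta F(W),W\rangle\le-\gamma|W|^2\qquad\text{for }|W|\le\ve_1,\quad|\theta-1|\le\eta_0 .
\]
In particular, $\operatorname{Re}(\theta\mu)<0$ for the roots $\mu$ of \eqref{char}. Choose $y_1>0$ with $|W(y_1)|<\ve_1$. The solution of $dW/dy=\theta F(W)$ that starts from $W(y_1)$ at $y=0$ exists for all $y\ge0$ and is $O(e^{-\gamma y})$. It is holomorphic in $\theta$ and depends only on the product $\theta y$. This extends $W$ holomorphically to the sector $\{y_1+\theta y:\ y>0,\ |\theta-1|<\eta_0\}$.

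Finally, $P$ and $Z$ are real analytic on $\R$. So they extend to a thin rectangle around $[-3y_0,3y_1]$.

The three regions are convex and symmetric about the real axis, so the extensions agree on their overlaps. Let $\eta<\min\{\frac14,\frac{\eta_0}2\}$ be small and let $|\theta-1|\le\eta$. The point $\theta y$ lies in the half-plane for $y\le-2y_0$, and in the rectangle for $-2y_0\le y\le2y_1$. For $y\ge2y_1$ it equals $y_1+\theta'(y-y_1)$ with $|\theta'-1|\le2\eta$, so it lies in the sector. The stated bounds follow.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-carleman}]
We use $\tau$ as the time variable and put $v=e^\Phi\psi$. Then $e^\Phi(\psi_\tau+\psi_{rr})=\mathcal Sv+\mathcal Av$, where
\[
\mathcal Sv=v_{rr}+(\Phi_r^2-\Phi_\tau)v,\qquad \mathcal Av=v_\tau-2\Phi_rv_r-\Phi_{rr}v .
\]
Integration by parts produces no boundary terms and gives
\[
2\iint\mathcal Sv\,\mathcal Av=\iint4\Phi_{rr}v_r^2+\big(4\Phi_r^2\Phi_{rr}-4\Phi_r\Phi_{r\tau}+\Phi_{\tau\tau}-\Phi_{rrrr}\big)v^2 .
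\]
From $(\mathcal Sv+\frac v{2\tau})^2\ge0$ we also get
\[
\iint(\mathcal Sv)^2\ge\iint\frac{v_r^2}\tau-\Big(\frac{\Phi_r^2-\Phi_\tau}\tau+\frac1{4\tau^2}\Big)v^2 .
\]
Let $k=\tau\Phi_r=\varphi'-\tau/r$, where $\varphi'=(1-r)/8$. Note that $\Phi_{rr}=r^{-2}-\frac1{8\tau}$. Adding the two displays, we find
\[
\iint e^{2\Phi}(\psi_\tau+\psi_{rr})^2\ge\iint\Big(\frac1{2\tau}+\frac4{r^2}\Big)v_r^2+Qv^2,
\]
where
\[
Q=\frac1{\tau^3}\Big(\varphi+4k\varphi'-\frac32k^2-\frac\tau4\Big)+\frac1{\tau^2r^2}\Big(4k^2-\frac{6\tau^2}{r^2}\Big).
\]

On the support of $v$ we have $\tau/r\le1/m$ and $\tau\le3/m$. So the first bracket in $Q$ equals
\[
\varphi+\frac52\varphi'^2+O\Big(\frac1m\Big)=a+\frac{8-3(1-r)^2}{128}+O\Big(\frac1m\Big).
\]
For $0<r\le\frac52$ and large $m$, this is at least $\frac1{128}$. For $r\le\frac12$ we have $\varphi'\ge\frac1{16}$, so the second bracket is also at least $\frac1{128}$ for large $m$. For $r\ge\frac12$ the second term of $Q$ is at least $-96$, which is negligible compared with $\tau^{-3}$. In both cases $Q\ge c\,\tau^{-2}r^{-2}$ with an absolute constant $c$.

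The lemma follows, since $e^\Phi\psi_r=v_r-kv/\tau$ and $|k|\le1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} S. Angenent. The zero set of a solution of a parabolic equation. \emph{J. Reine Angew. Math.}, 390:79--96, 1988.

\bibitem{CP} X.-Y. Chen and P. Pol\'a\v cik. Asymptotic periodicity of positive solutions of reaction diffusion equations on a ball. \emph{J. Reine Angew. Math.}, 472:17--51, 1996.

\bibitem{C} C. Collot. Nonradial type II blow up for the energy-supercritical semilinear heat equation. \emph{Anal. PDE}, 10:127--252, 2017.

\bibitem{CMR} C. Collot, F. Merle, and P. Rapha\"el. Strongly anisotropic type II blow up at an isolated point. \emph{J. Amer. Math. Soc.}, 33:527--607, 2020.

\bibitem{CT} J.-M. Coron and E. Tr\'elat. Global steady-state controllability of one-dimensional semilinear heat equations. \emph{SIAM J. Control Optim.}, 43:549--569, 2004.

\bibitem{dPMW} M. del Pino, M. Musso, and J. Wei. Geometry driven type II higher dimensional blow-up for the critical heat equation. \emph{J. Funct. Anal.}, 280:108788, 2021.

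\bibitem{dPMWZ} M. del Pino, M. Musso, J. Wei, and Y. Zhou. Collapsing-tube type II blow-up for the energy-supercritical heat equation. arXiv:2607.16733, 2026.

\bibitem{ESS} L. Escauriaza, G. Seregin, and V. \v Sver\'ak. Backward uniqueness for parabolic equations. \emph{Arch. Ration. Mech. Anal.}, 169:147--157, 2003.

\bibitem{FMP} M. Fila, H. Matano, and P. Pol\'a\v cik. Immediate regularization after blow-up. \emph{SIAM J. Math. Anal.}, 37:752--776, 2005.

\bibitem{GK} Y. Giga and R. V. Kohn. Characterizing blowup using similarity variables. \emph{Indiana Univ. Math. J.}, 36:1--40, 1987.

\bibitem{GL} Y.-J. L. Guo and W. Littman. Null boundary controllability for semilinear heat equations. \emph{Appl. Math. Optim.}, 32:281--316, 1995.

\bibitem{HV} M. A. Herrero and J. J. L. Vel\'azquez. Explosion de solutions d'\'equations paraboliques semilin\'eaires supercritiques. \emph{C. R. Acad. Sci. Paris S\'er. I Math.}, 319:141--145, 1994.

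\bibitem{JL} D. D. Joseph and T. S. Lundgren. Quasilinear Dirichlet problems driven by positive sources. \emph{Arch. Ration. Mech. Anal.}, 49:241--269, 1973.

\bibitem{LR} C. Laurent and L. Rosier. Exact controllability of nonlinear heat equations in spaces of analytic functions. arXiv:1812.06637, 2018.

\bibitem{MRR} P. Martin, L. Rosier, and P. Rouchon. Null controllability of the heat equation using flatness. \emph{Automatica}, 50:3067--3076, 2014.

\bibitem{MM04} H. Matano and F. Merle. On nonexistence of type II blowup for a supercritical nonlinear heat equation. \emph{Comm. Pure Appl. Math.}, 57:1494--1541, 2004.

\bibitem{MM09} H. Matano and F. Merle. Classification of type I and type II behaviors for a supercritical nonlinear heat equation. \emph{J. Funct. Anal.}, 256:992--1064, 2009.

\bibitem{Miz} N. Mizoguchi. Nonexistence of type II blowup solution for a semilinear heat equation. \emph{J. Differential Equations}, 250:26--32, 2011.

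\bibitem{N} L. Nirenberg. An abstract form of the nonlinear Cauchy--Kowalewski theorem. \emph{J. Differential Geom.}, 6:561--576, 1972.

\bibitem{PQS} P. Pol\'a\v cik, P. Quittner, and P. Souplet. Singularity and decay estimates in superlinear problems via Liouville-type theorems. II. Parabolic equations. \emph{Indiana Univ. Math. J.}, 56:879--908, 2007.

\bibitem{Q} P. Quittner. Optimal Liouville theorems for superlinear parabolic problems. \emph{Duke Math. J.}, 170:1113--1136, 2021.

\bibitem{QS} P. Quittner and P. Souplet. \emph{Superlinear parabolic problems}. Second edition, Birkh\"auser/Springer, Cham, 2019.

\bibitem{QS26} P. Quittner and P. Souplet. Oscillatory blow-up and gradient estimates for semilinear heat equations. arXiv:2608.14257, 2026.

\bibitem{Sch} R. Schweyer. Type II blow-up for the four dimensional energy critical semi linear heat equation. \emph{J. Funct. Anal.}, 263:3922--3983, 2012.

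\bibitem{Seki} Y. Seki. Type II blow-up mechanisms in a semilinear heat equation with critical Joseph--Lundgren exponent. \emph{J. Funct. Anal.}, 275:3380--3456, 2018.

\bibitem{T} A. Tychonoff. Th\'eor\`emes d'unicit\'e pour l'\'equation de la chaleur. \emph{Mat. Sb.}, 42:199--216, 1935.

\bibitem{WW} K. Wang and J. Wei. Refined blowup analysis and nonexistence of type II blowups for an energy critical nonlinear heat equation. arXiv:2101.07186, 2021.

\end{thebibliography}

\end{document}
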